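\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{property}{Property}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Stationary Frequent Directions:\\ $\mathcal{H}_2$ Model Reduction with a Global Guarantee}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm for $\mathcal{H}_2$ model reduction whose error is bounded in terms of the global optimum. Its input is a stable linear time-invariant system $h$, with any number of inputs and outputs, and a target order $r$. It returns a stable system $\tilde h$ of order at most $r$ such that, for every $k\le r$,
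\[
\|h-\tilde h\|^2\;\le\;(1+\eta)\,\frac{r+1}{r+1-k}\;\opt_k .
\]
Here $\opt_k$ is the least squared $\mathcal{H}_2$ error of a system of order $k$, and the running time is polynomial in the input length and $\log(1/\eta)$. The factor does not depend on the order, damping or conditioning of $h$. It is essentially $k+1$ at order $k$, and it is $1+\varepsilon$ at order $\lceil k+k/\varepsilon\rceil$. The algorithm also returns a lower bound on $\opt_k$. As a consequence, a $(1+\varepsilon)$-approximation of order at most $k$ can be found in time $2^{\poly(k/\varepsilon)}$ times a fixed polynomial.

The method is to move a Frequent Directions sketch along the dynamics of the system until it reaches an equilibrium. The equilibrium is unique and can be computed by convex programming.
\end{abstract}

\section{Introduction}

Linear models of circuits, structures and discretized differential equations often have far more states than one can afford to simulate or control. Model reduction replaces such a system by one with few states and nearly the same input--output behavior~\cite{Ant05}. A standard measure of the error is the $\mathcal{H}_2$ norm, the root mean square output under white noise input. For one input and one output, minimizing it is the classical problem of best rational approximation in the Hardy space $H^2$.

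The problem has been studied since the work of Meier and Luenberger~\cite{ML67} and Wilson~\cite{Wil70}. It is not convex, and it can have many local minima. The existing methods fall into three main groups. The first truncates the system according to its Hankel singular values~\cite{Moo81,Glo84}. This takes polynomial time and has excellent guarantees in other norms, but the $\mathcal{H}_2$ error can exceed the optimum by an arbitrary factor. The second searches for a critical point of the $\mathcal{H}_2$ error~\cite{HB85,BCO91,GAB08}. It is very effective in practice, but a critical point can also be arbitrarily bad. The third finds all critical points by algebraic elimination~\cite{HMC07,AVD21}. It is exact, but has no polynomial time bound when the reduced order is part of the input.

This leaves a basic question. \emph{Can one compute in polynomial time a reduced model whose $\mathcal{H}_2$ error is provably comparable to the best possible?} We know of no earlier algorithm whose approximation factor is bounded by a function of $k$ alone, even if it may use $100k$ states to compete with $k$.

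We answer the question affirmatively by a fourth approach, based on the shrinking step of the Frequent Directions sketch of Ghashami, Liberty, Phillips and Woodruff~\cite{GLPW15}. We prove a relative error bound and a uniform bound on the residual, show how to attain them in polynomial time, and derive an approximation scheme at the prescribed order.

\subsection{Notation and preliminaries}

For matrices, $\|\cdot\|$ is the spectral norm, $\|\cdot\|_F$ is the Frobenius norm and $\ip XY=\tr(X^TY)$. For symmetric $X$, the matrix $X_+$ is obtained by replacing the negative eigenvalues by zero. It is the Euclidean projection of $X$ onto the positive semidefinite cone.

A \emph{realization} of size $n$ is a triple $(A,B,C)\in\R^{n\times n}\times\R^{n\times m}\times\R^{p\times n}$ in which $A$ has spectral radius less than one. The \emph{system} it defines is the impulse response $h=(h_t)_{t\ge0}$, where $h_t=CA^tB$. So all systems here are stable and in discrete time. Continuous time is treated in Section~\ref{sec:cont}, and a feedthrough term can simply be copied to the reduced model. The \emph{order} of $h$ is the least size of a realization, and a realization of that size is \emph{minimal}. The order of a sum is at most the sum of the orders. We write
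\[
\ip gh=\sum_{t\ge0}\ip{g_t}{h_t},\qquad \|h\|^2=\ip hh,\qquad
\opt_k=\inf\{\|h-g\|^2: g\text{ has order at most }k\}.
\]
Note that $\opt_k$ is a squared error and that $\opt_0=\|h\|^2$.

For a minimal realization, $W=\sum_t(A^t)^TC^TCA^t$ is positive definite. Changing coordinates by $W^{1/2}$ gives the \emph{normal form}, in which
\begin{equation}\label{eq:normal}
A^TA+C^TC=I .
\end{equation}
We use this form unless we say otherwise. Then $\|A\|,\|C\|\le1$, and the map $Ox=(CA^tx)_{t\ge0}$ is an isometry from $\R^n$ into $\ell^2=\ell^2(\mathbb{N};\R^p)$. The backward shift $(Sy)_t=y_{t+1}$ satisfies $SO=OA$. We regard $h$ as the matrix $OB$, whose $m$ columns lie in $\ell^2$. In particular $\|h\|=\|B\|_F$. Finally, $P_\infty=\sum_tA^tBB^T(A^t)^T$ is the reachability Gramian and $\tau=\tr P_\infty$.

\subsection{Sketching by shrinking}

Frequent Directions~\cite{Lib13,GP14,GLPW15} is a matrix analogue of the Misra--Gries counter~\cite{MG82}. It reads the rows of a matrix $X$ and keeps a positive semidefinite approximation of $X^TX$ of rank less than $\ell$. After adding a row, it lowers all $\ell$ top eigenvalues by the smallest of them.

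Its analysis is a piece of double counting. Let $E$ be the total matrix removed and let $\delta$ be the sum of the amounts subtracted. No direction loses more than $\delta$, but $\tr E\ge\ell\delta$. The best $k$-dimensional subspace accounts for at most $k\delta$ of this trace. The rest lies in the orthogonal complement, so it is at most the optimal rank-$k$ error. Therefore
\begin{equation}\label{eq:fd}
\ell\delta\;\le\;\tr E\;\le\;(\text{optimal error})+k\delta ,
\end{equation}
no matter how many times the sketch was compressed. This argument is the idea we borrow.

\subsection{Connection to model reduction}

Drive the system with white noise. Its state covariance evolves by $P\leftarrow APA^T+BB^T$. We can view $P$ as a sketch that is moved by $A$ and then receives the columns of $B$, again and again. A reduced model must keep the rank of $P$ small, so it has to compress in every round, forever. An analysis that loses a factor for each compression is of no use here, while \eqref{eq:fd} loses none.

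A second difficulty has no counterpart in sketching. The reduced model must be time-invariant, so the compression has to be the same in every round. We therefore look for an \emph{equilibrium}
\begin{equation}\label{eq:equil}
P=(APA^T+BB^T-\delta I)_+ .
\end{equation}
It turns out that the trace removed in one round at equilibrium bounds the squared $\mathcal{H}_2$ error of a model of order $\mathrm{rank}\,P$. The same trace obeys \eqref{eq:fd}, with the best subspace replaced by the best shift-invariant subspace.

\subsection{Main results}

For each threshold $\delta>0$, Algorithm~\ref{alg:one} turns the solution of \eqref{eq:equil} into a system $\hat h$.

\begin{theorem}\label{thm:main}
For every system $h$, every $\delta>0$ and every integer $k\ge0$,
\[
\mathrm{order}(\hat h)\le k+\opt_k/\delta\qquad\text{and}\qquad\|h-\hat h\|^2\le\opt_k+k\delta .
\]
Moreover, $\ip g{h-\hat h}^2\le k\delta\,\|g\|^2$ for every system $g$ of order at most $k$.
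\end{theorem}

The last bound says that no small model explains much of the residual. It plays the role of the covariance bound of Frequent Directions. A good threshold can be found without knowing $\opt_k$. Below, the input is any rational realization, and $L$ is its length in bits.

\begin{theorem}\label{thm:alg}
Given $h$, an integer $r\ge0$ and $\eta\in(0,1]$, a deterministic algorithm running in time $\poly(L,\log(1/\eta))$ returns a rational realization of a system $\tilde h$ of order at most $r$, and a number $\lambda\ge0$, such that
\begin{enumerate}
\item[(a)] $\|h-\tilde h\|^2\le(1+\eta)(r+1)\lambda$;
\item[(b)] $\opt_k\ge(r+1-k)\lambda$ for every $k\le r$;
\item[(c)] $\ip g{h-\tilde h}^2\le(1+\eta)\,j\lambda\,\|g\|^2$ for every $j$ and every $g$ of order at most $j$.
\end{enumerate}
In particular, $\|h-\tilde h\|^2\le(1+\eta)\frac{r+1}{r+1-k}\opt_k$ for every $k\le r$.
\end{theorem}

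Setting $r=k$ gives the factor $(1+\eta)(k+1)$. Setting $r=2k-1$ gives $2(1+\eta)$. For $r=\lceil k+k/\varepsilon\rceil$ we have $\frac{r+1}{r+1-k}\le1+\frac{\varepsilon k}{k+\varepsilon}$, so a small $\eta$ gives the factor $1+\varepsilon$. Part (c) lets us also reach $1+\varepsilon$ with no extra states.

\begin{theorem}\label{thm:fpt}
Given $h$, $k\ge1$ and $\varepsilon\in(0,1]$, one can find in time $2^{\poly(k/\varepsilon)}\poly(L)$ a realization, with real algebraic entries, of a system $g$ of order at most $k$ with $\|h-g\|\le(1+\varepsilon)\sqrt{\opt_k}$.
\end{theorem}

The standard truncation method has no such guarantee, and the bound on the residual is tight.

\begin{theorem}\label{thm:lower}
Let $r\ge1$.
\begin{enumerate}
\item[(a)] For every $K$ there is a system whose balanced truncation to order $r$ has squared error greater than $K\cdot\opt_1$. This truncation is a critical point of the $\mathcal{H}_2$ error.
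\item[(b)] There is a system $h$ such that, for every $\tilde h$ of order at most $r$, some $g\ne0$ of order one has $\ip g{h-\tilde h}^2\ge\frac{\opt_k}{r+1-k}\|g\|^2$ for all $k\le r$.
\end{enumerate}
\end{theorem}

We do not determine whether the factor $k+1$ at order $k$ can be improved in time polynomial in both $L$ and $k$.

\subsection{Practical implications}

The number $\lambda$ is a certificate. It bounds from below the error of every model of order $k\le r$, so it can be used to assess the output of any other method. The reduced model is always stable, and no initial guess is needed. It can also serve as the starting point of a descent method, which then inherits the guarantee.

A finite list of measured impulse response coefficients is itself a system. Suppose it lies within $\theta$ of an unknown system $g$ of order $k$. Then $r=2k-1$ and $\eta=1$ give $\|\tilde h-g\|\le3\theta$, whatever the length of the list or the poles of $g$. Our results are theoretical, and we report no experiments.

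\section{Stationary Frequent Directions}

Algorithm~\ref{alg:one} repeats the step ``move, insert, shrink'' with a fixed threshold. It then projects the system onto the surviving directions, using basis vectors that are shortened to match the shrinking. These shortened vectors add damping to the reduced model, and the analysis depends on them.

\begin{algorithm}[h]
\caption{Stationary Frequent Directions}\label{alg:one}
\begin{algorithmic}
\STATE \textbf{Input:} $(A,B,C)$ in normal form, $\delta>0$
\STATE $P\leftarrow$ limit of the iteration $P\leftarrow(APA^T+BB^T-\delta I)_+$, started at $0$
\STATE $M\leftarrow APA^T+BB^T$
\STATE $\Lambda\leftarrow$ diagonal matrix of the $s$ eigenvalues of $M$ that exceed $\delta$
\STATE $V\leftarrow$ the $n\times s$ matrix of corresponding orthonormal eigenvectors
\STATE $U\leftarrow V(I-\delta\Lambda^{-1})^{1/2}$
\STATE \textbf{return} the system $\hat h$ realized by $(U^TAU,\;U^TB,\;CU)$
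\end{algorithmic}
\end{algorithm}

\subsection{The equilibrium}

Write $T(P)=(APA^T+BB^T-\delta I)_+$. Since $A$ is stable, there is an $N\ge1$ with $\|A^N\|^2\le1/2$.

\begin{lemma}\label{lem:fixed}
The map $T^N$ is a contraction in the Frobenius norm, with factor at most $(1-\frac1{16N})^{1/2}$. Hence $T$ has a unique fixed point $P_\delta$, to which the iteration converges. Moreover $0\preceq P_\delta\preceq P_\infty$.
\end{lemma}
\begin{proof}
Like every projection onto a closed convex set, the positive part satisfies
\[
\|X_+-Y_+\|_F^2+\|(X_+-Y_+)-(X-Y)\|_F^2\le\|X-Y\|_F^2 .
\]
Let $D_j$ be the difference of two trajectories of $T$ after $j$ steps, and let $R_j=D_{j+1}-AD_jA^T$. Then
\[
\|D_{j+1}\|_F^2+\|R_j\|_F^2\le\|AD_jA^T\|_F^2\le\|D_j\|_F^2 .
\]
Unrolling $D_{j+1}=AD_jA^T+R_j$ and applying Cauchy--Schwarz gives
\[
\|D_N\|_F\le\tfrac12\|D_0\|_F+\sum_{j<N}\|R_j\|_F\le\tfrac12\|D_0\|_F+\sqrt{N\big(\|D_0\|_F^2-\|D_N\|_F^2\big)} .
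\]
So the ratio $\rho=\|D_N\|_F/\|D_0\|_F$ satisfies $\rho\le3/4$ or $N(1-\rho^2)\ge1/16$. In both cases $\rho^2\le1-\frac1{16N}$, and Banach's theorem applies. Finally, if $0\preceq P\preceq P_\infty$, then $0\preceq T(P)\preceq APA^T+BB^T\preceq P_\infty$.
\end{proof}

For the rest of this section $P=P_\delta$, and $M,\Lambda,V,U,s$ are as in the algorithm. Put
\[
E=M-P,\qquad\Delta=\tr E,\qquad F=UU^T .
\]
Thus $E$ is the matrix removed in one round. The matrices $M,P,E,F$ have common eigenvectors, and $P=V(\Lambda-\delta I)V^T$. Since $M\preceq P_\infty$, we have
\begin{equation}\label{eq:F}
MF=FM=P,\qquad \|F\|\le1-1/\kappa,\quad\text{where }\kappa=1+\tau/\delta .
\end{equation}
In particular $\|U^TAU\|\le\|F\|<1$, so the reduced model is stable. Its impulse response is $\hat h_t=C(FA)^tFB$. If $s=0$, then $F=0$ and $\hat h=0$.

\subsection{Error bound}

The first two bounds of Theorem~\ref{thm:main} follow from three properties of $\Delta$.

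\begin{property}\label{p:one}
$0\preceq E\preceq\delta I$ and $s\delta\le\Delta$.
\end{property}
\begin{proof}
An eigenvalue $\mu\ge0$ of $M$ gives the eigenvalue $\min(\mu,\delta)$ of $E$. At least $s$ of these equal $\delta$.
\end{proof}

\begin{property}\label{p:two}
$\|h-\hat h\|^2\le\Delta=\|h\|^2-\tr(CPC^T)$.
\end{property}
\begin{proof}
By \eqref{eq:normal},
\[
\Delta=\tr(PA^TA)+\|B\|_F^2-\tr P=\|h\|^2-\tr(CPC^T).
\]
Next, $\ip h{\hat h}=\tr(CXC^T)$, where $X=\sum_tA^tBB^TF(A^TF)^t$. This matrix solves
\[
X=(AXA^T+BB^T)F .
\]
The equation has only one solution, because $\|A\|\le1$ and $\|F\|<1$. By \eqref{eq:F}, $P$ is a solution. Hence $\ip h{\hat h}=\tr(CPC^T)$.

Finally, let $Y_j=\sum_{t<j}(FA)^tFBB^TF(A^TF)^t$. Then $Y_0=0$ and $Y_{j+1}=F(AY_jA^T+BB^T)F$. If $Y_j\preceq P$, then $Y_{j+1}\preceq FMF=FP\preceq P$. By induction, $\|\hat h\|^2=\lim_j\tr(CY_jC^T)\le\tr(CPC^T)$. Altogether,
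\[
\|h-\hat h\|^2=\|h\|^2-2\ip h{\hat h}+\|\hat h\|^2\le\|h\|^2-\tr(CPC^T).\qedhere
\]
\end{proof}

\begin{property}\label{p:three}
$\Delta\le\opt_k+k\delta$ for every $k\ge0$.
\end{property}
\begin{proof}
Let $g$ have a realization $(A_g,B_g,C_g)$ of size at most $k$. The sequences $(C_gA_g^tx)_{t\ge0}$ form a subspace $\mathcal{W}\subset\ell^2$ of dimension at most $k$. It contains the columns of $g$, and $S\mathcal{W}\subseteq\mathcal{W}$. Let $Q$ be the orthogonal projection onto $\mathcal{W}^\perp$. Then $Qg=0$ and $QS=QSQ$.

We split $\Delta=\tr(OEO^*)$ between $\mathcal{W}$ and its complement. By Property~\ref{p:one},
\[
\tr\big((I-Q)OEO^*\big)\le k\delta .
\]
For the other part, factor $P=ZZ^T$. Then
\begin{align*}
\tr(QOEO^*)&=\|QOAZ\|_F^2+\|QOB\|_F^2-\|QOZ\|_F^2&&E=APA^T+BB^T-P\\
&=\|QSQOZ\|_F^2+\|Qh\|^2-\|QOZ\|_F^2&&OA=SO,\ \ QS=QSQ\\
&\le\|Qh\|^2&&\|QS\|\le1\\
&\le\|h-g\|^2&&Qg=0 .
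\end{align*}
Add the two parts and take the infimum over $g$.
\end{proof}

Properties~\ref{p:one} and~\ref{p:three} give $s\delta\le\Delta\le\opt_k+k\delta$, the stationary form of \eqref{eq:fd}. Since $\hat h$ has order at most $s$, this is the first bound of Theorem~\ref{thm:main}. Properties~\ref{p:two} and~\ref{p:three} give the second.

\subsection{The residual}

We prove the last bound of Theorem~\ref{thm:main}. The plan is to write $\ip g{h-\hat h}$ as the inner product of two matrices, one of small rank and one of small spectral norm.

Let $Z=V(\Lambda-\delta I)^{1/2}$ and $R=[AZ,\;B]$, so that $ZZ^T=P$ and $RR^T=M$. Define the $(s+m)\times s$ matrix
\[
G=R^TV\Lambda^{-1}(\Lambda-\delta I)^{1/2}.
\]
Using $MV=V\Lambda$, we get
\[
RG=Z,\qquad G^TG=I-\delta\Lambda^{-1}\prec I,\qquad ZG^T=FR .
\]
Write $G^T=[G_1,\;G_2]$, where $G_1$ is $s\times s$. The last identity says $ZG_1=FAZ$ and $ZG_2=FB$. Hence $\hat h_t=CZG_1^tG_2$.

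Let $g$ have order at most $k$, with normal form $(A_g,B_g,C_g)$ and isometry $O_g$. Set
\[
Y=\sum_{t\ge0}A_g^tB_g(G_1^tG_2)^T,\qquad R_g=[A_gY,\;B_g].
\]
The series converges because $\|G_1\|<1$. From the definition of $Y$,
\[
R_gG=A_gYG_1^T+B_gG_2^T=Y\qquad\text{and}\qquad\ip{C_gY}{CZ}=\ip g{\hat h}.
\]
For sequences $y,y'\in\ell^2$ we have $\ip{Sy}{Sy'}=\ip y{y'}-\ip{y_0}{y_0'}$. Therefore
\[
\ip{O_gR_g}{OR}=\ip{SO_gY}{SOZ}+\ip gh=\ip{O_gY}{OZ}-\ip g{\hat h}+\ip gh .
\]
With $\Gamma=(I-GG^T)^{1/2}$, this becomes
\[
\ip g{h-\hat h}=\ip{O_gR_g}{OR}-\ip{O_gR_gG}{ORG}=\ip{O_gR_g\Gamma}{OR\Gamma}.
\]
The second matrix has spectral norm at most $\sqrt\delta$, because $R\Gamma^2R^T=M-P=E$. The first has rank at most $k$, and its squared Frobenius norm is
\[
\|R_g\|_F^2-\|Y\|_F^2=\|A_gY\|_F^2+\|B_g\|_F^2-\|Y\|_F^2\le\|g\|^2 .
\]
So its nuclear norm is at most $\sqrt k\,\|g\|$. This gives $|\ip g{h-\hat h}|\le\sqrt{k\delta}\,\|g\|$ and completes the proof of Theorem~\ref{thm:main}.\qed

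\section{Running Time Analysis}

By Lemma~\ref{lem:fixed}, the iteration in Algorithm~\ref{alg:one} reaches relative accuracy $\zeta$ in $O(N^2\log(1/\zeta))$ rounds. For a lightly damped system, $N$ can be exponential in $L$. In this section we replace the iteration by a convex program and then search for the threshold.

We first collect some routine facts about precision. Gaussian elimination gives a minimal rational realization $(A_0,B_0,C_0)$, of size $n$ and length $\poly(L)$. We assume $n\ge1$. Its two Gramians solve nonsingular rational linear systems. So $\|h\|^2$ and $\tau$ are rationals of length $\poly(L)$, and the eigenvalues of $W$ lie between $2^{-\poly(L)}$ and $2^{\poly(L)}$. Symmetric eigendecompositions with error $2^{-b}$ take time polynomial in $b$ and the length of the matrix, for example by Jacobi's method. Hence the normal form is computable to $b$ bits in time $\poly(L,b)$.

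The operator $\mathcal{L}(X)=X-AXA^T$ is similar, through $W^{1/2}\otimes W^{1/2}$, to the nonsingular rational matrix $I-A_0\otimes A_0$. Therefore $\|\mathcal{L}^{-1}\|\le2^{\poly(L)}$.

\begin{lemma}\label{lem:omega}
One can compute a rational $\omega\ge2^{-\poly(L)}$ such that $\opt_k\ge\omega$ for all $k<n$.
\end{lemma}
\begin{proof}
The block Hankel matrix $[h_{i+j}]_{0\le i,j<n}$ has rank $n$, by minimality. It is rational of length $\poly(L)$, so its $n$th singular value $\sigma$ is at least $2^{-\poly(L)}$. If $g$ has order less than $n$, its Hankel matrix has rank less than $n$. Each coefficient appears at most $n$ times, so $n\|h-g\|^2\ge\sigma^2$.
\end{proof}

\subsection{Computing the equilibrium}

We use the ellipsoid method in the following form.

\begin{fact}[{\cite[Theorem 4.3.13]{GLS88}}]\label{fact:gls}
Let $\mathcal{K}$ be a convex body with known inner and outer balls and a weak membership oracle. Let $\phi$ be a convex function with an oracle that evaluates it to any requested accuracy. Given $\zeta>0$, one can find in oracle-polynomial time a point $y$ within distance $\zeta$ of $\mathcal{K}$ such that $\phi(y)\le\phi(x)+\zeta$ for every $x$ whose $\zeta$-ball lies in $\mathcal{K}$.
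\end{fact}

\begin{lemma}\label{lem:convex}
For rational $\delta>0$, the matrix $P_\delta$ can be computed to Frobenius error $2^{-b}$ in time polynomial in $L$, $b$ and the length of $\delta$.
\end{lemma}
\begin{proof}
Let $\mathcal{K}=\{X\succeq0:\tr X\le\tau\}$, which contains $P_\delta$. For symmetric $P$, define
\[
H(P)=\mathcal{L}(P)-BB^T+\delta I,
\]
\[
\phi(P)=\max_{X\in\mathcal{K}}\ip{P-X}{H(P)}=\ip P{H(P)}+\tau\max\{0,-\lambda_{\min}(H(P))\}.
\]
For every symmetric $D$ we have $\|D-\mathcal{L}(D)\|_F=\|ADA^T\|_F\le\|D\|_F$. Expanding the square gives
\begin{equation}\label{eq:mono}
\ip D{\mathcal{L}(D)}\ge\tfrac12\|\mathcal{L}(D)\|_F^2\ge\frac{\|D\|_F^2}{2\|\mathcal{L}^{-1}\|^2}.
\end{equation}
So $\phi$ is a convex quadratic plus a maximum of affine functions, and is convex.

At the equilibrium, $H(P_\delta)=\delta I-E$. This matrix is positive semidefinite and vanishes on the range of $P_\delta$. Thus $\ip{P_\delta}{H(P_\delta)}=0$ and $\phi(P_\delta)=0$. For $P\in\mathcal{K}$ and $D=P-P_\delta$, the choice $X=P_\delta$ gives
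\[
\phi(P)\ge\ip D{H(P)}=\ip D{\mathcal{L}(D)}+\ip P{H(P_\delta)}\ge2^{-\poly(L)}\|D\|_F^2 ,
\]
by \eqref{eq:mono}. Hence any near-minimizer of $\phi$ on $\mathcal{K}$ is close to $P_\delta$.

The set $\mathcal{K}$ contains the ball of radius $\tau/2n$ around $(\tau/2n)I$, and lies in the ball of radius $\tau$ around $0$. Within distance one of $\mathcal{K}$, the function $\phi$ has Lipschitz constant at most $\beta=2^{\poly(L)}(1+\delta)$. Both oracles of Fact~\ref{fact:gls} run in polynomial time. Moving $P_\delta$ a fraction $2n\zeta/\tau$ of the way to the center gives a point $x$ whose $\zeta$-ball lies in $\mathcal{K}$, with $\phi(x)=O(n\beta\zeta)$. So the point of $\mathcal{K}$ nearest to the output has value $O(n\beta\zeta)$. It suffices to take $\log(1/\zeta)$ polynomially large.
\end{proof}

\subsection{Choosing the threshold}

We now prove Theorem~\ref{thm:alg}. If $n\le r$, return $h$ and $\lambda=0$. Otherwise run Algorithm~\ref{alg:two}. We write $\Delta(\delta)$ for the value of $\Delta$ at threshold $\delta$. It is computable to any accuracy by Property~\ref{p:two} and Lemma~\ref{lem:convex}. The search does not need $\Delta(\delta)/\delta$ to be monotone.

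\begin{algorithm}[h]
\caption{Reduction to order $r$}\label{alg:two}
\begin{algorithmic}
\STATE \textbf{Input:} a system $h$ of order $n>r$, accuracy $\eta$
\STATE $\xi\leftarrow\eta\omega/(20(r+1))$,\quad $\delta_-\leftarrow0$,\quad $\delta_+\leftarrow2\|h\|^2$
\WHILE{$\delta_+-\delta_->\xi$}
\STATE $\delta\leftarrow(\delta_-+\delta_+)/2$
\STATE compute $\tilde\Delta$ with $|\tilde\Delta-\Delta(\delta)|\le\xi/2$
\STATE \textbf{if} $\tilde\Delta\le(r+1)\delta-\xi$ \textbf{then} $\delta_+\leftarrow\delta$ \textbf{else} $\delta_-\leftarrow\delta$
\ENDWHILE
\STATE \textbf{return} a rounding $\tilde h$ of the model $\hat h$ at threshold $\delta_+$, and $\lambda=\delta_+-3\xi$
\end{algorithmic}
\end{algorithm}

The loop maintains two invariants:
\begin{equation}\label{eq:inv}
\Delta(\delta_+)<(r+1)\delta_+,\qquad\opt_k\ge(r+1-k)(\delta_--2\xi)\quad\text{for all }k\le r .
\end{equation}
They hold initially, because $\Delta\le\|h\|^2$. An update of $\delta_+$ clearly preserves the first. When $\delta_-$ is updated we have $\Delta(\delta)>(r+1)\delta-2\xi$, and Property~\ref{p:three} gives the second. There are $\poly(L,\log(1/\eta))$ iterations. At the end $\lambda\le\delta_--2\xi$, which proves (b).

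From now on let $\delta=\delta_+$. By \eqref{eq:inv} and Property~\ref{p:one}, $s\le r$. By Lemma~\ref{lem:omega} and Property~\ref{p:two},
\[
\omega\le\opt_r\le\|h-\hat h\|^2<(r+1)\delta .
\]
It follows that $\lambda\ge(1-3\eta/20)\delta$ and that $\kappa=1+\tau/\delta\le2^{\poly(L)}$.

It remains to round. We have $F=f(M)$, where $f(x)=1-\delta/x$ for $x>\delta$ and $f(x)=0$ otherwise. This function is $1/\delta$-Lipschitz, so the map $M\mapsto f(M)$ is $1/\delta$-Lipschitz in the Frobenius norm. Thus $F$ is computable to any accuracy. It is positive semidefinite of rank at most $r$. The top $r$ eigenpairs of a good approximation therefore give a rational $n\times r$ matrix $\tilde U$ such that $\tilde F=\tilde U\tilde U^T$ is within $\zeta$ of $F$. Let $\tilde A,\tilde B,\tilde C$ be rational and within $\zeta$ of $A,B,C$ in the Frobenius norm. We output
\[
(\tilde U^T\tilde A\tilde U,\;\tilde U^T\tilde B,\;\tilde C\tilde U),\qquad\text{so that}\quad\tilde h_t=\tilde C(\tilde F\tilde A)^t\tilde F\tilde B .
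\]
For $\zeta\le1/(8\kappa)$, \eqref{eq:F} gives $\|\tilde F\|\,\|\tilde A\|\le1-1/(2\kappa)$, so the output is stable. Replacing one factor at a time,
\[
\|\tilde h-\hat h\|\le O(\zeta)\,(1+\|h\|)\sum_{t\ge0}(t+1)\Big(1-\frac1{2\kappa}\Big)^t=O\big(\zeta\kappa^2(1+\|h\|)\big).
\]
With polynomially many bits, this is at most $(\eta/10)\sqrt\delta$. By the bound on $\|h-\hat h\|$ above and by Theorem~\ref{thm:main},
\[
\|h-\tilde h\|\le\Big(1+\frac\eta{10}\Big)\sqrt{(r+1)\delta},\qquad
|\ip g{h-\tilde h}|\le\Big(1+\frac\eta{10}\Big)\sqrt{j\delta}\,\|g\|
\]
for every $g$ of order at most $j$. Since $(1+\eta/10)^2\le(1+\eta)(1-3\eta/20)$ on $(0,1]$, parts (a) and (c) follow.\qed

\subsection{An approximation scheme at the prescribed order}

To prove Theorem~\ref{thm:fpt}, we use $\tilde h$ as a small surrogate for $h$ and optimize against it directly. If $n\le k$, return $h$. Otherwise apply Theorem~\ref{thm:alg} with $\eta=1$ and $r=k+\lceil25k/\varepsilon^2\rceil$. Put
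\[
\nu=\max\{k\lambda,\;\varepsilon^2\omega/25\}.
\]
Part (b) and Lemma~\ref{lem:omega} give $\nu\le\varepsilon^2\opt_k/25$.

Suppose $g$ has order at most $k$, and that $\|\tilde h-g\|^2$ is within $\nu$ of its infimum over such systems. Let $g'$ be any system of order at most $k$. Put $x=\|h-g\|$ and $y=\|h-g'\|$. The difference $g'-g$ has order at most $2k$ and norm at most $x+y$. By part (c),
\[
x^2-y^2=\|\tilde h-g\|^2-\|\tilde h-g'\|^2+2\ip{h-\tilde h}{g'-g}\le\nu+4\sqrt\nu\,(x+y).
\]
Equivalently, $(x-2\sqrt\nu)^2\le(y+2\sqrt\nu)^2+\nu$. So $x\le y+5\sqrt\nu$. Taking the infimum over $g'$ gives $x\le(1+\varepsilon)\sqrt{\opt_k}$.

It remains to find $g$. Let $(A',B',C')$ be the rational realization of $\tilde h$, of size at most $r$. Project each $g_t$ onto the column space of $C'$ on the left and onto the row space of $B'$ on the right. This increases neither the order of $g$ nor its distance to $\tilde h$. So we may assume that $g$ is realized by $(A_g,XB',C'Y)$, where $A_g$ is $k\times k$ and $X,Y$ have at most $kr$ entries each.

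Put $\bar A=\diag(A',A_g)$, $\bar B=[I;X]B'$ and $\bar C=C'[I,-Y]$. Then $A_g$ is stable and $\|\tilde h-g\|^2\le c$ if and only if there are matrices $J$ and $\Xi$ with
\[
JJ^T-A_gJJ^TA_g^T=I,\qquad\Xi=\bar A\Xi\bar A^T+\bar B\bar B^T,\qquad\tr(\Xi\bar C^T\bar C)\le c .
\]
These are $O(r^2)$ polynomial conditions of degree at most four in $O(r^2)$ variables. For $q\ge2$ such conditions in $v$ variables, with rational coefficients of length $b$, feasibility can be decided and a real algebraic solution found in time $q^{O(v)}\poly(b)$~\cite{BPR96}. Bisection on $c\in[0,\|\tilde h\|^2]$ down to width $\nu$ finds $g$ in time $r^{O(r^2)}\poly(L)$.\qed

\subsection{Continuous time}\label{sec:cont}

In continuous time, the eigenvalues of $A$ have negative real part, the impulse response is $Ce^{At}B$, and the inner product is an integral over $t\ge0$. The Cayley transform
\[
(A,B,C)\mapsto(A_d,B_d,C)=\big((I+A)(I-A)^{-1},\;(I-A)^{-1}B,\;C\big)
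\]
is a rational bijection onto the stable discrete-time realizations of the same size. The inner product of two continuous-time systems is $\tr(CXC'^T)$, where $AX+XA'^T+BB'^T=0$. This equation is equivalent to $X-A_dXA_d'^T=2B_dB_d'^T$. So the transform halves all inner products and preserves orders. Theorems~\ref{thm:alg} and~\ref{thm:fpt} therefore hold in continuous time as well, after doubling $\lambda$.

\section{Lower Bounds}

We prove Theorem~\ref{thm:lower} with two diagonal systems of order $r+1$.

\subsection{Balanced truncation and critical points}

In normal form, balanced truncation restricts the system to the top $r$ eigenvectors of $P_\infty$. A lightly damped mode can have a large eigenvalue there while carrying little energy. Choose $\theta,a\in(0,1)$ with $Kr\theta^2<1$ and $1-a^2<\theta^2$, and let
\[
A=\diag(0,aI_r),\qquad B=\diag(1,\theta I_r),\qquad C=\diag\big(1,\sqrt{1-a^2}\,I_r\big).
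\]
This is a normal form, and $P_\infty=\diag(1,\frac{\theta^2}{1-a^2}I_r)$. Balanced truncation keeps the last $r$ states and has squared error $1$. Keeping only the first state has squared error $r\theta^2$. Thus $K\cdot\opt_1<1$.

The residual of the truncation is supported on the entry from input $1$ to output $1$. In the truncated realization, the first column of the input matrix and the first row of the output matrix are zero. A perturbation of the realization therefore changes that entry only to second order. So the gradient of the squared error vanishes, which proves (a).

\subsection{Tightness of the bounds}

Let $h_0=I_{r+1}$ and $h_t=0$ for $t\ge1$. A system $g$ of order at most $k$ has $\mathrm{rank}\,g_0\le k$, so $\opt_k=r+1-k$. If $\tilde h$ has order at most $r$, there is a unit vector $v$ with $\tilde h_0v=0$. Let $g_0=vv^T$ and $g_t=0$ for $t\ge1$. Then $g$ has order one, $\|g\|=1$ and $\ip g{h-\tilde h}=1$. This proves (b).\qed

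The same example shows that our analysis of Algorithm~\ref{alg:one} is exact. Here $P_\delta=\max(1-\delta,0)I$, which has rank at most $r$ only when $\hat h=0$. The squared error is then $r+1=\frac{r+1}{r+1-k}\opt_k$. This last statement concerns our algorithm only, and is not a hardness result.

\section{Related Work on Model Reduction and Sketching}

\paragraph{Truncation.}
Balanced truncation~\cite{Moo81} and optimal Hankel-norm approximation~\cite{AAK71,Glo84} come with $\mathcal{H}_\infty$ error bounds in terms of the discarded Hankel singular values. Those bounds do not compare the $\mathcal{H}_2$ error with $\opt_k$. The closest algorithmic relatives of Algorithm~\ref{alg:one} are the low-rank Gramian iterations of Gugercin, Sorensen and Antoulas~\cite{GSA03} and of Chahlaoui and Van Dooren~\cite{CV05}. They compress a Gramian factor by a truncated SVD in each round and do not shrink the directions they keep.

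\paragraph{Local and algebraic methods.}
The first-order conditions go back to~\cite{ML67,Wil70,HB85}. Computing the error from Gramians, as in Property~\ref{p:two}, is standard in that literature. The conditions underlie gradient methods~\cite{BCO91} and the iterative rational Krylov algorithm~\cite{GAB08}, for which local convergence is known for symmetric systems~\cite{FBG12}. Global algebraic methods appear in~\cite{HMC07,AVD21}. Baratchart, Chevillard and Qian~\cite{BCQ16} derive lower bounds on the optimal scalar error from Hankel operators. The description of low-order models by shift-invariant subspaces, used in Property~\ref{p:three}, is classical. Our lower bound comes with a model that matches it up to a factor depending only on $k$ and $r$.

\paragraph{Sources of the techniques.}
The shrinking step is due to Liberty~\cite{Lib13}. The relative error argument \eqref{eq:fd} is due to Ghashami and Phillips~\cite{GP14}, and we follow its form in~\cite{GLPW15}. Equation \eqref{eq:equil} is a semidefinite complementarity problem for the Stein operator. Such problems were studied by Gowda and Parthasarathy~\cite{GP00}, and monotone ones are known to be amenable to convex programming~\cite{KSH97}. The function $\phi$ is the usual gap function of a variational inequality. What we add is the link between this equilibrium and the optimal $\mathcal{H}_2$ error.

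Optimizing against a small surrogate, as in Theorem~\ref{thm:fpt}, is a familiar strategy in sketching~\cite{FSS13}. For matrix product states, Cedillo Vayson de Pradenne and Cotler~\cite{CC26} recently gave a compression that preserves overlaps with all states of bounded bond dimension, with an error independent of the system size. Theorem~\ref{thm:alg}(c) is a guarantee of the same kind for time-invariant systems.

\paragraph{Summary of bounds.}
Table~\ref{tab} lists the guarantees. The last column is the worst-case ratio of the squared error to $\opt_k$.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Method&Order&Time&Ratio\\
\hline
Balanced truncation~\cite{Moo81}&any $r\ge k$&polynomial&unbounded\\
An arbitrary critical point&$k$&--&unbounded\\
Algebraic methods~\cite{HMC07,AVD21}&$k$&no polynomial bound&$1$\\
\hline\hline
Theorem~\ref{thm:alg}&$k$&polynomial&$(1+\eta)(k+1)$\\
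Theorem~\ref{thm:alg}&$\lceil k+k/\varepsilon\rceil$&polynomial&$1+\varepsilon$\\
Theorem~\ref{thm:fpt}&$k$&$2^{\poly(k/\varepsilon)}\poly(L)$&$(1+\varepsilon)^2$\\
\hline
\end{tabular}
\caption{Guarantees for $\mathcal{H}_2$ model reduction.}\label{tab}
\end{table}

\begin{thebibliography}{99}
\small
\bibitem{AAK71} V. M. Adamjan, D. Z. Arov and M. G. Krein. Analytic properties of Schmidt pairs for a Hankel operator and the generalized Schur--Takagi problem. \emph{Math. USSR-Sbornik} 15, 1971.
\bibitem{AVD21} O. M. Agudelo, C. Vermeersch and B. De Moor. Globally optimal $\mathcal{H}_2$-norm model reduction: a numerical linear algebra approach. \emph{IFAC-PapersOnLine} 54, 2021.
\bibitem{Ant05} A. C. Antoulas. \emph{Approximation of Large-Scale Dynamical Systems}. SIAM, 2005.
\bibitem{BCO91} L. Baratchart, M. Cardelli and M. Olivi. Identification and rational $L^2$ approximation: a gradient algorithm. \emph{Automatica} 27, 1991.
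\bibitem{BCQ16} L. Baratchart, S. Chevillard and T. Qian. Minimax principle and lower bounds in $H^2$-rational approximation. \emph{J. Approx. Theory} 206, 2016.
\bibitem{BPR96} S. Basu, R. Pollack and M.-F. Roy. On the combinatorial and algebraic complexity of quantifier elimination. \emph{J. ACM} 43, 1996.
\bibitem{CC26} C. Cedillo Vayson de Pradenne and J. Cotler. Proper agnostic learning of matrix product states and tree tensor networks. arXiv:2609.30148, 2026.
\bibitem{CV05} Y. Chahlaoui and P. Van Dooren. Model reduction of time-varying systems. In \emph{Dimension Reduction of Large-Scale Systems}, Springer, 2005.
\bibitem{FSS13} D. Feldman, M. Schmidt and C. Sohler. Turning big data into tiny data: constant-size coresets for $k$-means, PCA and projective clustering. \emph{SODA}, 2013.
\bibitem{FBG12} G. Flagg, C. Beattie and S. Gugercin. Convergence of the iterative rational Krylov algorithm. \emph{Systems Control Lett.} 61, 2012.
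\bibitem{GLPW15} M. Ghashami, E. Liberty, J. M. Phillips and D. P. Woodruff. Frequent Directions: simple and deterministic matrix sketching. arXiv:1501.01711, 2015.
\bibitem{GP14} M. Ghashami and J. M. Phillips. Relative errors for deterministic low-rank matrix approximations. \emph{SODA}, 2014.
\bibitem{Glo84} K. Glover. All optimal Hankel-norm approximations of linear multivariable systems and their $L^\infty$-error bounds. \emph{Int. J. Control} 39, 1984.
\bibitem{GP00} M. S. Gowda and T. Parthasarathy. Complementarity forms of theorems of Lyapunov and Stein, and related results. \emph{Linear Algebra Appl.} 320, 2000.
\bibitem{GLS88} M. Gr\"otschel, L. Lov\'asz and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{GAB08} S. Gugercin, A. C. Antoulas and C. Beattie. $\mathcal{H}_2$ model reduction for large-scale linear dynamical systems. \emph{SIAM J. Matrix Anal. Appl.} 30, 2008.
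\bibitem{GSA03} S. Gugercin, D. C. Sorensen and A. C. Antoulas. A modified low-rank Smith method for large-scale Lyapunov equations. \emph{Numer. Algorithms} 32, 2003.
\bibitem{HMC07} B. Hanzon, J. M. Maciejowski and C. T. Chou. Optimal $H_2$ order-one reduction by solving eigenproblems for polynomial equations. Preprint, 2007.
\bibitem{HB85} D. C. Hyland and D. S. Bernstein. The optimal projection equations for model reduction and the relationships among the methods of Wilson, Skelton, and Moore. \emph{IEEE Trans. Automat. Control} 30, 1985.
\bibitem{KSH97} M. Kojima, S. Shindoh and S. Hara. Interior-point methods for the monotone semidefinite linear complementarity problem in symmetric matrices. \emph{SIAM J. Optim.} 7, 1997.
\bibitem{Lib13} E. Liberty. Simple and deterministic matrix sketching. \emph{KDD}, 2013.
\bibitem{ML67} L. Meier and D. G. Luenberger. Approximation of linear constant systems. \emph{IEEE Trans. Automat. Control} 12, 1967.
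\bibitem{MG82} J. Misra and D. Gries. Finding repeated elements. \emph{Sci. Comput. Program.} 2, 1982.
\bibitem{Moo81} B. C. Moore. Principal component analysis in linear systems: controllability, observability, and model reduction. \emph{IEEE Trans. Automat. Control} 26, 1981.
\bibitem{Wil70} D. A. Wilson. Optimum solution of model-reduction problem. \emph{Proc. IEE} 117, 1970.
\end{thebibliography}

\end{document}
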